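\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}
\newcommand\g{{\mathfrak g}}
\newcommand\dg{{\mathfrak{dg}}}
\newcommand\MM{{\mathfrak M}}
\newcommand\one{{\mathbf 1}}
\newcommand\ba{{\mathbf a}}
\newcommand\bb{{\mathbf b}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Koszulity modulo $p$ and lower bounds in all depths]{Depth-graded motivic Lie algebras modulo $p$: koszulity and lower bounds in all depths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conjecturally, the Lie algebra generated by the depth-graded zeta elements $\bar\sigma_3,\bar\sigma_5,\ldots$ has no relations other than the quadratic ones given by period polynomials, and its enveloping algebra is Koszul. We prove the counterparts of both statements modulo $3$, in every weight and depth, together with analogues over all finite fields. We also obtain a monomial basis and all the homology groups. It follows that over $\Q$, the products $\bar\sigma_{2i_1+1}\cdots\bar\sigma_{2i_d+1}$ with $i_{k+1}\leq 3i_k$ are linearly independent. This gives a lower bound in all depths for Brown's conjecture on totally odd multizeta values. It also shows that in every depth $d$, the dimensions appearing in the motivic Broadhurst--Kreimer conjecture have the predicted order of magnitude $w^{d-1}$ as the weight $w\equiv d \bmod 2$ grows. The conjectures over $\Q$ are not proved here.
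\end{abstract}

\maketitle

\section*{Introduction}

\subsection{The background}
Let $\mathcal A$ be the algebra of motivic multizeta values (MZVs) modulo $\zeta^{\mathfrak m}(2)$. It is graded by weight and filtered by depth. By \cite{B1}, it is dual to the enveloping algebra of a free Lie algebra $\mathfrak{u^m}$ with generators $\sigma_3,\sigma_5,\ldots$. The depth-graded Lie algebra $\dg:=\mathrm{gr}_{dpth}(\mathfrak{u^m})$ is not free: the classes $\bar\sigma_{2i+1}$ satisfy quadratic relations, indexed by the space $\mathsf P$ of even period polynomials of cusp forms.

Write $b(w,d)$ for the dimension of $\mathrm{gr}_{dpth}(\mathcal A)$ in weight $w$ and depth $d$. The motivic form of the Broadhurst--Kreimer (BK) conjecture (\cite{BK,B2}) is
\begin{equation}\label{eq:BK}
\sum_{w,d} b(w,d)s^wt^d\overset{?}{=}\frac1{1-\mathbb O t+\mathbb S t^2-\mathbb S t^4},
\end{equation}
where $\mathbb O=s^3/(1-s^2)$ and $\mathbb S=s^{12}/((1-s^4)(1-s^6))$. Let $b^{odd}(w,d)$ be the dimension of the subspace spanned by the \emph{totally odd} MZVs, whose arguments are all odd and $\geq3$. It is bounded below by the rank of an explicit integer matrix $C_{w,d}$, and Brown conjectures (\cite{B2}, \S10)
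\begin{equation}\label{eq:odd}
\sum_{w,d} b^{odd}(w,d)s^wt^d\overset{?}{=}\sum_{w,d}\mathrm{rk}(C_{w,d})s^wt^d\overset{?}{=}\frac1{1-\mathbb O t+\mathbb S t^2}.
\end{equation}

Brown derived (\ref{eq:BK}) from a conjecture on the homology of $\dg$. Enriquez and Lochak \cite{EL} showed that this conjecture amounts to a presentation together with a koszulity statement. For the subalgebra $\dg^{odd}$ generated by the $\bar\sigma_{2i+1}$, it predicts the following:

$\bullet$ {\it presentation:} $\dg^{odd}$ is the quadratic Lie algebra $\MM_0:=\mathbb L(\bar\sigma_3,\bar\sigma_5,\ldots)/(\mathsf P)$;

$\bullet$ {\it koszulity:} the algebra $U(\MM_0)$ is Koszul.

The presentation is known in depth $2$ (\cite{GKZ,Sch}) and in depth $3$ (\cite{G1}), and depth $4$ is related to the cohomology of $\mathrm{GL}_4(\Z)$ in \cite{G2}. The rank of $C_{w,2}$ is computed in \cite{BS}. In higher depth, the work on (\ref{eq:odd}) consists of conditional results and of upper bounds (\cite{T,Li,DMNW}; see in particular \cite{DMNW}, \S1.3, which reports an upper bound of Tasaka for $\mathrm{rk}(C_{w,d})$ in all depths). The opposite problem is to show that there are no further relations, and so to bound the dimensions from below. We know of no earlier lower bound of the conjectured order of magnitude that holds in arbitrary depth.

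\subsection{Contents of the paper}
The equations defining $\mathsf P$ and the elements $\bar\sigma_{2i+1}$ make sense over $\Z$. Our main result is that over $\F_3$, the presentation and the koszulity statement both hold in all depths.

Section \ref{sec1} recalls the Ihara action. In Section \ref{sec2}, we solve the period polynomial equations over a finite field $\F_q$, for exponents lying in one class modulo $q-1$. When $q=3$, this is no restriction on even exponents. In Section \ref{sec3}, we deduce that the associated quadratic algebra is Koszul, and we compute its homology. In Section \ref{sec4}, we show that the quadratic Lie algebra embeds in the Ihara Lie algebra over $\F_q$. The reason is that modulo the period polynomials, each Ihara derivation of depth one becomes inner.

The remaining sections return to characteristic zero. For an integer $\lambda\geq2$, let $N_\lambda(w,d)$ be the number of sequences $(a_1,\ldots,a_d)$ of positive even integers such that
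$$
a_1+\cdots+a_d=w-d,\qquad a_{k+1}\leq\lambda a_k\quad(1\leq k<d).
$$
In Section \ref{sec5}, we show that $C_{w,d}$ has rank exactly $N_p(w,d)$ modulo $p$, for $p=2,3$. This gives the coefficientwise inequality
$$
\sum_{w,d} b^{odd}(w,d)s^wt^d\geq\Big(1-\frac{s^3}{1-s^2}\,t+\frac{s^{12}}{(1-s^2)(1-s^8)}\,t^2-\cdots\Big)^{-1},
$$
to be compared with (\ref{eq:odd}); the full series is (\ref{eq:N3}). We also prove the conjectured presentation over $\Q$, in all depths, for certain subalgebras. For every $n\geq1$, the elements $\bar\sigma_{2n+1},\bar\sigma_{2n+3},\ldots,\bar\sigma_{6n+1}$ generate a free Lie algebra, and all relations among $\bar\sigma_3,\bar\sigma_5,\bar\sigma_7,\bar\sigma_9$ follow from Ihara's relation. In Section \ref{sec6}, we add an upper bound and obtain, for each fixed $d$,
$$
N_3(w,d)\leq b^{odd}(w,d)\leq b(w,d)\leq N_5(w,d)+O(w^{d-2}).
$$
Both ends have order $w^{d-1}$ when $w\equiv d\bmod 2$. What remains open is explained in Remark \ref{rem:open}.

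Several of the ideas used here have precedents. Reduction modulo $2$ or $3$ was used by Deligne \cite{D} to prove freeness of depth-graded Lie algebras at certain roots of unity. An Ihara derivation also becomes inner, in a different representation, in Willwacher's account \cite{W} of OpenAI's proof of the Deligne--Drinfeld conjecture. Sections \ref{sec2} and \ref{sec3} were suggested by three results on Steinberg modules: the admissible basis of the Steinberg summand \cite{MP}, the koszulity of the Steinberg monoid of a field \cite{MNP}, and the relation of this monoid with polylogarithms \cite{CRR}. The proofs below do not rely on these results.

\section{The Ihara action and the depth-graded motivic Lie algebra}\label{sec1}

This section fixes notation for the Ihara action (Subsection \ref{ss:action}) and for the quadratic relations (Subsection \ref{ss:quad}). It then lists the motivic facts we need (Subsection \ref{ss:mot}). We follow the conventions of \cite{B2}, \S\S2 and 6.

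\subsection{The Lie algebra $\g_K$ and the module $M_K$}\label{ss:action}
Let $K$ be $\Z$ or a field. Let $\g_K\subset K\langle e_0,e_1\rangle$ be the space of Lie polynomials in the elements
$$
\xi_a:=\mathrm{ad}(e_0)^a(e_1),\qquad a\geq0.
$$
The weight is the total degree and the depth is the degree in $e_1$. For $\phi\in\g_K$, let $D_\phi$ be the derivation $e_0\mapsto0$, $e_1\mapsto[\phi,e_1]$, and put $\phi\circ m:=D_\phi(m)+m\phi$ for $m\in K\langle e_0,e_1\rangle$. From now on $\g_K$ carries the \emph{Ihara bracket} $\{\phi,\psi\}:=\phi\circ\psi-\psi\circ\phi$, which is the opposite of the bracket in \cite{EL}. Then $\circ$ is an action of $\g_K$, hence of $U(\g_K)$.

The span of the words beginning with $e_0$ is a submodule. Let $M_K$ be the quotient. Sending $e_1e_0^{a_1}\cdots e_1e_0^{a_d}$ to $x_1^{a_1}\cdots x_d^{a_d}$ gives
$$
M_K\simeq\bigoplus_{d\geq0}K[x_1,\ldots,x_d]=T(K[x]).
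$$
We write $\one$ for the unit of this tensor algebra, which must not be confused with the generator $x^0$. We often write $x,y$ for $x_1,x_2$.

The concatenation product of $\xi_{a_1},\ldots,\xi_{a_d}$ has class $(-x_1)^{a_1}(x_1-x_2)^{a_2}\cdots(x_{d-1}-x_d)^{a_d}$ in $M_K$. These polynomials are linearly independent, so
\begin{equation}\label{eq:inj}
\text{the map }\g_K\to M_K,\ \phi\mapsto\phi\circ\one,\text{ is injective.}
\end{equation}

Assume that $(-1)^a=1$ in $K$. Expanding the definition for $g\in K[x_1,\ldots,x_{d-1}]$ gives
$$
\xi_a\circ g=x_1^a\,g(x_2,\ldots,x_d)+\sum_{i=1}^{d-1}(x_{i+1}-x_i)^a\big(g(\ldots,\widehat{x_{i+1}},\ldots)-g(\ldots,\widehat{x_i},\ldots)\big).
$$
Equivalently,
\begin{equation}\label{eq:action}
\xi_a\circ g=x^a\otimes g+\partial_a(g),
\end{equation}
where $\partial_a$ is the derivation of $T(K[x])$ given on generators by
\begin{equation}\label{eq:partial}
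\partial_a(x^b)=(y-x)^a(x^b-y^b).
\end{equation}

\subsection{Quadratic relations}\label{ss:quad}
Let $P=\sum_{a<b}P_{ab}(x^ay^b-x^by^a)$, where all the exponents satisfy $(-1)^a=(-1)^b=1$ in $K$. By (\ref{eq:action}),
$$
\sum_{a<b}P_{ab}\{\xi_a,\xi_b\}\circ\one=P(x,y)+P(y-x,x)-P(y-x,y).
$$
By (\ref{eq:inj}) and a change of variables, $\sum_{a<b}P_{ab}\{\xi_a,\xi_b\}$ therefore vanishes if and only if
\begin{equation}\label{eq:three}
P(x,y)=P(x,x+y)+P(x+y,y).
\end{equation}

The space $\mathsf P$ consists of the antisymmetric solutions of (\ref{eq:three}) in $x^2y^2\Q[x^2,y^2]$. Let $\mathsf P_w$ be its part of degree $w-2$. Let $\mathsf S_w$ be the real vector space of cusp forms of weight $w$ for $\mathrm{SL}_2(\Z)$ with real Fourier coefficients. By the Eichler--Shimura theorem (see \cite{KZ}, \S1), there is an isomorphism $\mathsf S_w\simeq\mathsf P_w\otimes\mathbb R$ with the following property. For even $a$ with $0<a<w-2$, the coefficient of $x^ay^{w-2-a}$ in the image of $f$ is
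\begin{equation}\label{eq:ES}
\pm\binom{w-2}a r_a(f),\qquad\text{where }r_a(f):=\int_0^\infty f(\mathrm it)t^a\,dt.
\end{equation}

\subsection{Motivic facts}\label{ss:mot}
We use the following results of \cite{B1,B2}. The Lie algebra $\mathfrak{u^m}\subset\g_\Q$ is generated by elements $\sigma_{a+1}$ of weight $a+1$, for even $a\geq2$. They can be normalized so that their depth one part is
$$
\bar\sigma_{a+1}=\xi_a.
$$
The graded Lie algebra $\dg$ is a bigraded subalgebra of $\g_\Q$, and $\mathrm{gr}_{dpth}(\mathcal A)$ is dual to $U(\dg)$. Under this duality, the class of $\zeta^{\mathfrak m}(b_1+1,\ldots,b_d+1)$ is, up to sign, the linear form taking $u$ to the coefficient of $x_1^{b_1}\cdots x_d^{b_d}$ in $u\circ\one$.

Brown's matrix $C_{w,d}$ has rows and columns indexed by the $d$-tuples of positive even integers with sum $w-d$. Its entry $(\ba,\bb)$ is the coefficient of $x_1^{b_1}\cdots x_d^{b_d}$ in $\xi_{a_1}\circ(\cdots\circ(\xi_{a_d}\circ\one))$. It follows that (\cite{B2}, \S10; \cite{T}, \S2)
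\begin{equation}\label{eq:rank}
\mathrm{rk}(C_{w,d})\leq b^{odd}(w,d)\leq b(w,d).
\end{equation}

\section{Period polynomials over a finite field}\label{sec2}

In this section, we introduce the analogue $R$ of $\mathsf P$ over $\F_q$ and its versions $R_k$ in $k$ variables (Subsection \ref{ss:R}). We restrict the possible initial monomials of their elements (Subsection \ref{ss:initial}), then construct a basis (Subsection \ref{ss:rho}).

\subsection{The spaces $V$, $R$ and $R_k$}\label{ss:R}
Fix a prime power $q$. By a \emph{progression} we mean the set $\Sigma$ of all positive integers in one residue class modulo $q-1$; if $q$ is odd, we require its elements to be even. The positive multiples of $q-1$ form a progression $\Sigma_0$. The main example is $q=3$, $\Sigma=\{2,4,6,\ldots\}$.

Fix a progression $\Sigma$, and let $V\subset\F_q[x]$ be the span of the $x^a$, $a\in\Sigma$. We give $x^a$ weight $a+1$ and depth $1$. The character $\chi(\mu):=\mu^a$ of $\F_q^\times$ does not depend on $a\in\Sigma$, and $\chi(-1)=1$. A polynomial lies in $V^{\otimes k}$ if and only if it is divisible by $x_1\cdots x_k$ and is multiplied by $\chi(\mu)$ when any one variable is multiplied by $\mu\in\F_q^\times$.

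Let $R\subset V\otimes V$ be the space of solutions of (\ref{eq:three}) such that $P(y,x)=-P(x,y)$. Set $R_0:=\F_q$, $R_1:=V$ and
$$
R_k:=\bigcap_{i=0}^{k-2}V^{\otimes i}\otimes R\otimes V^{\otimes k-2-i}\qquad(k\geq2).
$$

Elements of $R$ can be built from periodic polynomials, in the way classical period polynomials are built from Eichler integrals.

\begin{lemma}\label{lem:periodic}
If $E\in V\otimes V$ satisfies $E(x,x+y)=E(x,y)$, then $E(x,y)-E(y,x)$ lies in $R$.
\end{lemma}

{\em Proof.} For $P(x,y):=E(x,y)-E(y,x)$, periodicity gives
$$
P(x,x+y)+P(x+y,y)=P(x,y)+E(x+y,y)-E(x+y,x).
$$
Moreover $E(x+y,y)=E(x+y,-x)=E(x+y,x)$, by periodicity and because $\chi(-1)=1$. \hfill\qed

\subsection{Initial monomials}\label{ss:initial}
A sequence $\ba=(a_1,\ldots,a_k)\in\Sigma^k$ is called \emph{admissible} if $a_{i+1}\leq qa_i$ for all $i<k$. It is called \emph{steep} if $a_{i+1}>qa_i$ for all $i<k$. We use the same words for the monomial $x^\ba:=x_1^{a_1}\cdots x_k^{a_k}$. The \emph{initial monomial} of a nonzero polynomial is the one whose exponent sequence is lexicographically smallest.

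Let $\delta_k:=\det(x_j^{q^{i-1}})_{1\leq i,j\leq k}$ be the Moore determinant. A substitution $\gamma\in\mathrm{GL}_k(\F_q)$ multiplies it by $\det\gamma$. In particular, it is unchanged by the two substitutions occurring in (\ref{eq:three}). Its initial term is $x_1x_2^q\cdots x_k^{q^{k-1}}$, and
$$
\delta_2=xy^q-x^qy=-y\prod_{\mu\in\F_q}(x-\mu y).
$$

Let $P\in R$ be homogeneous and nonzero, with initial monomial $x^ay^b$. Then $x^a$ divides $P$, and so does $y^a$ by antisymmetry. By (\ref{eq:three}), $x^a$ divides $P(x+y,y)$, which means that $(x-y)^a$ divides $P$. Since $P(x,\mu y)=\chi(\mu)P(x,y)$, the same holds for $(x-\mu y)^a$ for every $\mu\in\F_q^\times$. Hence
\begin{equation}\label{eq:div}
P=\delta_2^a\,Q
\end{equation}
for a homogeneous polynomial $Q$, which again satisfies (\ref{eq:three}). No nonzero constant satisfies (\ref{eq:three}), so $a+b>(q+1)a$. Thus $(a,b)$ is steep. As $R$ is graded, the conclusion holds for nonhomogeneous $P$ as well.

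Now let $x^\ba$ be the initial monomial of a nonzero element of $R_k$, and let $i<k$. The coefficient of $\prod_{j\neq i,i+1}x_j^{a_j}$ in this element is a polynomial in $x_i,x_{i+1}$ which lies in $R$. Its initial monomial is $x_i^{a_i}x_{i+1}^{a_{i+1}}$, so $a_{i+1}>qa_i$. This shows:

\begin{lemma}\label{lem:steep}
Every nonzero element of $R_k$ has a steep initial monomial.
\end{lemma}

By (\ref{eq:div}), we also have $P(x,x)=0$ for $P\in R$. So even in characteristic $2$, the elements of $R$ are combinations of the commutators $x^ay^b-x^by^a$.

\subsection{A basis of $R_k$}\label{ss:rho}
If $\ba\in\Sigma^k$ is steep, then
$$
\ba':=(a_2-qa_1,\ a_3-q^2a_1,\ \ldots,\ a_k-q^{k-1}a_1)
$$
is a steep sequence in $\Sigma_0^{k-1}$. We can therefore define polynomials $\rho_\ba$ by induction on $k$, for all progressions at once, by $\rho_\emptyset:=1$ and
$$
\rho_\ba:=\delta_k^{a_1}\,Q_\ba,\qquad Q_\ba:=\sum_{i=1}^k(-1)^{i-1}\rho_{\ba'}(x_1,\ldots,\widehat{x_i},\ldots,x_k).
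$$
For example,
$$
\rho_{(a)}=x^a,\qquad\rho_{(a,b)}=(xy^q-x^qy)^a(y^{b-qa}-x^{b-qa}).
$$
We check four properties by induction on $k$. We may assume $k\geq2$.

(i) \emph{$\rho_\ba$ lies in $V^{\otimes k}$.} Indeed $\delta_k^{a_1}$ does, and $Q_\ba$ is unchanged when a variable is multiplied by an element of $\F_q^\times$.

(ii) \emph{Every transposition of the variables multiplies $\rho_\ba$ by $-1$.} This holds for $Q_\ba$ because it holds for $\rho_{\ba'}$, and $\delta_k^{a_1}$ is symmetric because $\chi(-1)=1$.

(iii) \emph{$\rho_\ba$ satisfies (\ref{eq:three}) in the variables $x_1,x_2$.} It is enough to check this for $Q_\ba$. The terms with $i\geq3$ satisfy it by induction. The sum of the first two terms has the form $h(x_2)-h(x_1)$, with $h$ depending also on $x_3,\ldots,x_k$, and any such expression satisfies (\ref{eq:three}).

(iv) \emph{The initial term of $\rho_\ba$ is $x^\ba$.} The terms of $Q_\ba$ with $i\geq2$ are divisible by $x_1$. So the initial term of $Q_\ba$ is that of $\rho_{\ba'}(x_2,\ldots,x_k)$, and its product with the initial term of $\delta_k^{a_1}$ is $x^\ba$.

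By (ii) and (iii), $\rho_\ba$ satisfies (\ref{eq:three}) in every pair of consecutive variables, so it lies in $R_k$. Property (iv) and Lemma \ref{lem:steep} now give:

\begin{proposition}\label{prop:basis}
For every $k$, the polynomials $\rho_\ba$ with $\ba\in\Sigma^k$ steep form a basis of $R_k$.
\end{proposition}

\section{Admissible monomials and koszulity}\label{sec3}

We keep $q$ and $\Sigma$ fixed, and set
$$
\MM:=\mathbb L(V)/(R),\qquad U:=U(\MM)=T(V)/(R).
$$
Let $v_a\in U$ be the class of $x^a$, and write $v_\ba:=v_{a_1}\cdots v_{a_d}$.

If $b>qa$, the relation $\rho_{(a,b)}$ expresses $v_av_b$ as a combination of products $v_{a'}v_{b'}$ with $a'>a$ and $a'+b'=a+b$. Applying this rule inside a monomial produces lexicographically larger monomials of the same weight and depth. There are finitely many of these, so the process stops. Hence the admissible monomials span $U$.

Next consider depth $3$. In each weight, the depth $3$ part of $U$ has dimension
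$$
\dim V^{\otimes3}-\dim(R\otimes V)-\dim(V\otimes R)+\dim R_3.
$$
By Proposition \ref{prop:basis}, these four dimensions count the triples $(a,b,c)\in\Sigma^3$ of that weight subject respectively to no condition, to $b>qa$, to $c>qb$, and to both conditions. The total is the number of admissible triples. So the admissible monomials of depth $3$ are linearly independent.

The ambiguities of our rewriting rules all have depth $3$, so they are all resolvable. By the diamond lemma (\cite{Be}, Theorem 1.2), the admissible monomials form a basis of $U$. This is a Poincar\'e--Birkhoff--Witt basis in the sense of Priddy. A quadratic algebra with such a basis is Koszul (\cite{Pr}, Theorem 5.3; see also \cite{PP}, Chap. 4). In other words, $H_k(\MM)=\mathrm{Tor}_k^U(\F_q,\F_q)$ is concentrated in depth $k$. For any quadratic algebra, the depth $k$ part of this group is $R_k$, as one reads off from the bar complex. We conclude:

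\begin{theorem}\label{thm:koszul}
The monomials $v_\ba$ with $\ba$ admissible form a basis of $U(\MM)$, and this algebra is Koszul. For every $k$, one has $H_k(\MM)\simeq R_k$, with basis the polynomials $\rho_\ba$ for steep $\ba\in\Sigma^k$.
\end{theorem}

\section{Presentation of the Lie algebra generated in depth one}\label{sec4}

By Subsection \ref{ss:quad}, there is a Lie algebra morphism
$$
\varphi:\MM\to\g_{\F_q},\qquad v_a\mapsto\xi_a.
$$
It makes $M_{\F_q}$ a $U$-module. In Subsection \ref{ss:inner}, we construct a map $\pi:M_{\F_q}\to U$ under which the derivations $\partial_a$ become inner. In Subsection \ref{ss:faithful}, we use it to show that $\varphi$ is injective.

\subsection{The derivations $\partial_a$ modulo $R$}\label{ss:inner}
Let $\mathrm{pr}:T(\F_q[x])\to T(V)$ be the algebra morphism which fixes $x^b$ for $b\in\Sigma$ and kills $x^b$ for $b\notin\Sigma$. Let $\pi$ be its composition with $T(V)\to U$. Fix $a\in\Sigma$. We claim that for every $b\geq0$,
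\begin{equation}\label{eq:inner}
\pi(\partial_a(x^b))=\pi(x^b)v_a-v_a\pi(x^b).
\end{equation}

Suppose first that $b\notin\Sigma$, so that the right side is zero. If $b=0$, then $\partial_a(x^b)=0$ by (\ref{eq:partial}). If $b>0$, then $\partial_a(x^b)$ is homogeneous of degree $a+b\not\equiv2a\bmod(q-1)$, so none of its monomials lies in $V\otimes V$. In both cases the left side is zero too.

Suppose now that $b\in\Sigma$. In the binomial expansion of $(y-x)^ax^b$, the monomial $x^{b+j}y^{a-j}$ lies in $V\otimes V$ exactly when $q-1$ divides $j$ and $j<a$. For such $j$ we have $(-1)^j=1$ in $\F_q$. Therefore
\begin{equation}\label{eq:pr}
\mathrm{pr}\big((y-x)^ax^b\big)=x^by^a+E(x,y),\qquad E(x,y):=\sum_{\substack{0<j<a\\ q-1\,\mid\, j}}\binom aj x^{b+j}y^{a-j}.
\end{equation}
The sum $\sum_{\mu\in\F_q}\mu^j$ equals $-1$ if $j$ is a positive multiple of $q-1$, and vanishes for all other $j\geq0$. Hence
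$$
E(x,y)=-x^b\sum_{\mu\in\F_q}\big((y+\mu x)^a-(\mu x)^a\big).
$$
This expression is invariant under $y\mapsto x+y$. By Lemma \ref{lem:periodic}, $E(x,y)-E(y,x)$ lies in $R$. Since $(y-x)^a$ is symmetric, (\ref{eq:partial}) and (\ref{eq:pr}) give
$$
\mathrm{pr}(\partial_a(x^b))=x^by^a-x^ay^b+\big(E(x,y)-E(y,x)\big).
$$
Its image in $U$ is $v_bv_a-v_av_b$, which proves (\ref{eq:inner}).

The maps $g\mapsto\pi(\partial_a(g))$ and $g\mapsto\pi(g)v_a-v_a\pi(g)$ are derivations along $\pi$. By (\ref{eq:inner}) they agree on generators, so they are equal. Adding $\pi(x^a\otimes g)=v_a\pi(g)$ and using (\ref{eq:action}), we find:

\begin{proposition}\label{prop:key}
For $a\in\Sigma$ and $g\in M_{\F_q}$, one has $\pi(\xi_a\circ g)=\pi(g)\,v_a$.
\end{proposition}

\subsection{Injectivity of $\varphi$}\label{ss:faithful}
Iterating Proposition \ref{prop:key} gives
\begin{equation}\label{eq:reverse}
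\pi\big((v_{a_1}\cdots v_{a_d})\circ\one\big)=v_{a_d}\cdots v_{a_1}.
\end{equation}
Since $R$ consists of antisymmetric tensors, reversal of words induces an involution of $U$. By (\ref{eq:reverse}), this involution factors through $u\mapsto\mathrm{pr}(u\circ\one)$, so the latter map is injective. As $\MM$ embeds in $U$, an element of $\ker\varphi$ must be zero. This establishes:

\begin{theorem}\label{thm:pres}
The map $U(\MM)\to T(V)$, $u\mapsto\mathrm{pr}(u\circ\one)$, is injective. The morphism $\varphi$ identifies $\mathbb L(V)/(R)$ with the Lie subalgebra of $\g_{\F_q}$ generated by the $\xi_a$, $a\in\Sigma$.
\end{theorem}

\begin{remark}
Here is the first nontrivial instance of (\ref{eq:reverse}) for $q=3$. Keeping only positive even exponents, one computes over $\Z$ that $\xi_2\circ x^4$ gives $x^4y^2$ and that $\xi_4\circ x^2$ gives $6x^4y^2-5x^2y^4$. The second polynomial is $x^2y^4$ modulo $3$.
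\end{remark}

\section{Consequences in characteristic zero}\label{sec5}

We now apply Theorems \ref{thm:koszul} and \ref{thm:pres} to $\dg$ (Subsection \ref{ss:indep}), to some of its subalgebras (Subsection \ref{ss:sub}) and to Brown's matrix (Subsection \ref{ss:matrix}).

\subsection{Linear independence in $U(\dg)$}\label{ss:indep}
Let $q$ be odd, so that $\xi_a=\bar\sigma_{a+1}$ lies in $\dg$ for $a\in\Sigma$. For admissible $\ba$, the polynomials $(\bar\sigma_{a_1+1}\cdots\bar\sigma_{a_d+1})\circ\one$ have integer coefficients. Their images $v_\ba\circ\one$ in $M_{\F_q}$ are linearly independent by Theorems \ref{thm:koszul} and \ref{thm:pres}. So the polynomials themselves are linearly independent over $\Q$. We deduce:

\begin{theorem}\label{thm:indep}
Let $q$ be an odd prime power and let $\Sigma$ be a progression. The products $\bar\sigma_{a_1+1}\cdots\bar\sigma_{a_d+1}$, where $d\geq0$, $a_k\in\Sigma$ and $a_{k+1}\leq qa_k$, are linearly independent in $U(\dg)$.
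\end{theorem}

The depth-graded Grothendieck--Teichm\"uller and double shuffle Lie algebras, and the linearized double shuffle Lie algebra $\mathfrak{ls}$, all contain $\dg$ (see \cite{EL}, \S1). So the theorem holds for them too.

\subsection{Subalgebras with the conjectured presentation}\label{ss:sub}
Let $a\geq2$ be even. Every sequence with entries in $\{a,a+(q-1),\ldots,qa\}$ is admissible. By Theorem \ref{thm:indep}, the corresponding elements generate a free associative subalgebra of $U(\dg)$, and therefore a free Lie subalgebra of $\dg$.

Next let $\mathfrak h$ be the Lie algebra over $\Q$ with generators $z_2,z_4,z_6,z_8$ and the single relation $[z_2,z_8]=3[z_4,z_6]$. Since $x^2y^2(y^2-x^2)^3\in\mathsf P$, there is a morphism $\mathfrak h\to\dg$ sending $z_a$ to $\bar\sigma_{a+1}$. As in Section \ref{sec3}, $U(\mathfrak h)$ is spanned by the words with no factor $z_2z_8$. These are exactly the words in the four letters which are admissible for $q=3$. By Theorem \ref{thm:indep}, the map $U(\mathfrak h)\to U(\dg)$ is injective. We obtain:

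\begin{corollary}\label{cor:sub}
\begin{enumerate}
\item[i)] Let $a\geq2$ be even and let $q$ be an odd prime power. The $a+1$ elements $\bar\sigma_{a+1+j(q-1)}$, $0\leq j\leq a$, freely generate a Lie subalgebra of $\dg$. In particular this holds for $\bar\sigma_{2n+1},\bar\sigma_{2n+3},\ldots,\bar\sigma_{6n+1}$, for every $n\geq1$.
\item[ii)] The subalgebra of $\dg$ generated by $\bar\sigma_3,\bar\sigma_5,\bar\sigma_7,\bar\sigma_9$ is defined by the single relation $\{\bar\sigma_3,\bar\sigma_9\}=3\{\bar\sigma_5,\bar\sigma_7\}$.
\end{enumerate}
\end{corollary}

\subsection{Brown's matrix}\label{ss:matrix}
Take $q=3$ and $\Sigma=\{2,4,\ldots\}$. Modulo $3$, $C_{w,d}$ is the matrix in weight $w$ and depth $d$ of the composed map
$$
T(V)\twoheadrightarrow U\to T(V),
$$
where the second arrow is $u\mapsto\mathrm{pr}(u\circ\one)$. This arrow is injective by Theorem \ref{thm:pres}. So the rank is the dimension of $U$ in this bidegree, which is $N_3(w,d)$ by Theorem \ref{thm:koszul}.

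In characteristic $2$, the substitution $x_i\mapsto x_i^2$ transforms the action of $\xi_a$ into that of $\xi_{2a}$. So $C_{w,d}$ modulo $2$ is the matrix of the same composed map for $q=2$ and $\Sigma=\{1,2,\ldots\}$, with all exponents halved. Halving does not affect admissibility. Together with (\ref{eq:rank}), this gives:

\begin{theorem}\label{thm:rank}
For all $w,d$ and for $p=2,3$, the rank of $C_{w,d}$ modulo $p$ is $N_p(w,d)$. In particular, $N_3(w,d)\leq\mathrm{rk}(C_{w,d})\leq b^{odd}(w,d)$.
\end{theorem}

\section{The order of magnitude in the Broadhurst--Kreimer conjecture}\label{sec6}

To measure the lower bound of Theorem \ref{thm:rank}, we prove an upper bound of the same shape. We find initial monomials of period polynomials over $\Q$ (Subsection \ref{ss:periods}) and use them to bound $b(w,d)$ (Subsection \ref{ss:upper}). We then compute the numbers $N_\lambda(w,d)$ (Subsection \ref{ss:count}) and state the final result (Subsection \ref{ss:final}).

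\subsection{Initial monomials in $\mathsf P$}\label{ss:periods}
Let $n:=\dim\mathsf S_w$, and assume $n\geq1$. We need the fact that the periods $r_2,r_4,\ldots,r_{2n}$ are linearly independent on $\mathsf S_w$. More general independence results for periods are due to Lam \cite{La}; we include a short argument for this case.

Write $w=12n+4\alpha+6\beta$ with $0\leq\alpha\leq2$ and $0\leq\beta\leq1$. A nonzero $f\in\mathsf S_w$ is the product of $\Delta^nE_4^\alpha E_6^\beta$ with a polynomial of degree $<n$ in the modular invariant $j$. On the half-line $\{\mathrm it: t>1\}$, the forms $\Delta,E_4,E_6$ do not vanish and $j$ is injective. So the real function $f(\mathrm it)$ changes sign at $m-1$ points of $(1,\infty)$, for some $m$ with $1\leq m\leq n$.

By modularity,
$$
r_a(f)=\int_1^\infty f(\mathrm it)\kappa_a(t)\,dt,\qquad\kappa_a(t):=t^a+(-1)^{w/2}t^{w-2-a}.
$$
The polynomials $\kappa_2,\kappa_4,\ldots,\kappa_{2m}$ are linearly independent, since $2m<w-2-2m$. Choose a nonzero real combination $\kappa$ of them which vanishes at the $m-1$ points above. It has at most $2m$ terms, so by Descartes' rule it has at most $2m-1$ positive zeros, counted with multiplicity. These zeros are permuted by $t\mapsto1/t$, so at most $m-1$ of them lie in $(1,\infty)$. The chosen zeros are therefore simple, and there are no others in this interval. Hence $f(\mathrm it)\kappa(t)$ has constant sign there, and its integral is nonzero. So one of $r_2(f),\ldots,r_{2n}(f)$ is nonzero.

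By (\ref{eq:ES}), the coefficients of $x^ay^{w-2-a}$ for $a=2,4,\ldots,2n$ define an isomorphism $\mathsf P_w\simeq\Q^n$. Each of these monomials is thus the initial monomial of an element of $\mathsf P_w$.

Finally, let $a,b$ be positive and even with $b>5a$, and put $w:=a+b+2$. Then $6a+4\leq w\leq12n+14$, which forces $a\leq2n$. Thus:

\begin{lemma}\label{lem:five}
If $a,b$ are positive even integers with $b>5a$, there is an element $P^{a,b}\in\mathsf P_{a+b+2}$ with initial term $x^ay^b$.
\end{lemma}

\subsection{An upper bound}\label{ss:upper}
Let $D^\bullet$ be the decreasing filtration of $U(\mathfrak{u^m})$ induced by the depth. Its associated graded is $U(\dg)$. So $b(w,d)$ is at most the dimension of $U(\mathfrak{u^m})/D^{d+1}$ in weight $w$.

For $b>5a$, let $\tau_{a,b}\in\mathfrak{u^m}$ be obtained from $P^{a,b}$ by replacing each monomial $x^{a'}y^{b'}$ by $\sigma_{a'+1}\sigma_{b'+1}$. By Subsection \ref{ss:quad}, $\tau_{a,b}$ lies in $D^3$. The product $\sigma_{a+1}\sigma_{b+1}$ equals $\tau_{a,b}$ plus a combination of products $\sigma_{a'+1}\sigma_{b'+1}$ with $a'>a$.

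Apply this rule to words in the letters $\sigma$ and $\tau$. Each resulting word either has fewer letters $\sigma$, or has the same weight and the same pattern of letters, with a lexicographically larger sequence of indices. So the process stops, and $U(\mathfrak{u^m})$ is spanned by the words with no factor $\sigma_{a+1}\sigma_{b+1}$, $b>5a$.

A word with $k$ letters $\sigma$ and $l$ letters $\tau$ lies in $D^{k+3l}$, so only those with $k+3l\leq d$ matter. In weight $w$, the case $(k,l)=(d,0)$ gives $N_5(w,d)$ words. In all other cases $k+2l\leq d-1$. Such a word is determined by its pattern of letters and by $k+2l$ positive integers with a prescribed sum, so there are $O(w^{d-2})$ of them. This shows:

\begin{proposition}\label{prop:upper}
For fixed $d\geq1$, one has $b(w,d)\leq N_5(w,d)+O(w^{d-2})$.
\end{proposition}

\subsection{Counting admissible sequences}\label{ss:count}
Fix an integer $\lambda\geq2$ and put $[j]:=1+\lambda+\cdots+\lambda^{j-1}$. In this subsection, sequences have positive even entries, and the words steep and admissible refer to $\lambda$ in place of $q$.

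A steep sequence is given by $a_1=2n_1$ and $a_{i+1}=\lambda a_i+2n_{i+1}$, with arbitrary $n_i\geq1$. So the steep sequences of length $k$, counted by weight, have generating series
$$
A_k(s):=s^k\prod_{j=1}^k\frac{s^{2[j]}}{1-s^{2[j]}}.
$$
Consider the ways of cutting a nonempty sequence into a steep part followed by an admissible part. There are either none, or exactly two, at adjacent positions. Hence
\begin{equation}\label{eq:series}
\sum_{w,d}N_\lambda(w,d)s^wt^d=\Big(\sum_{k\geq0}(-t)^kA_k(s)\Big)^{-1}.
\end{equation}
For $\lambda=3$, this reads
\begin{equation}\label{eq:N3}
\sum_{w,d}N_3(w,d)s^wt^d=\Big(\sum_{k\geq0}(-t)^k\prod_{j=1}^k\frac{s^{3^j}}{1-s^{3^j-1}}\Big)^{-1}.
\end{equation}

For $k\geq1$, $s^{-k}A_k$ is a rational function of $z=s^2$. Its leading term at $z=1$ is $(1-z)^{-k}/([1]\cdots[k])$. Its other poles are roots of unity, and have order $<k$. Expanding (\ref{eq:series}), we get for fixed $d\geq1$ and $w\equiv d\bmod2$
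$$
N_\lambda(w,d)=c_\lambda(d)\,\frac{(w/2)^{d-1}}{(d-1)!}+O(w^{d-2}),
$$
where $\sum_dc_\lambda(d)t^d$ is the inverse of $\sum_k(-t)^k/([1]\cdots[k])$. By Euler's identity between the two $q$-exponential series,
\begin{equation}\label{eq:c}
c_\lambda(d)=\frac{\lambda^{d(d-1)/2}}{[1]\cdots[d]}=\prod_{j=1}^d\frac{1-\lambda^{-1}}{1-\lambda^{-j}}.
\end{equation}

\subsection{Conclusion}\label{ss:final}
Theorems \ref{thm:koszul}, \ref{thm:pres}, \ref{thm:indep} and \ref{thm:rank} for $q=3$, together with Proposition \ref{prop:upper} and the preceding count, yield:

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(a)] The Lie subalgebra of $\g_{\F_3}$ generated by $\bar\sigma_3,\bar\sigma_5,\ldots$ is defined by the quadratic relations attached to the period polynomials over $\F_3$. Its enveloping algebra is Koszul, with Hilbert series (\ref{eq:N3}).
\item[(b)] The products $\bar\sigma_{2i_1+1}\cdots\bar\sigma_{2i_d+1}$ with $i_k\geq1$ and $i_{k+1}\leq3i_k$ are linearly independent in $U(\dg)$. Moreover $b(w,d)\geq b^{odd}(w,d)\geq N_3(w,d)$ for all $w$ and $d$.
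\item[(c)] Fix $d\geq1$. As $w\to\infty$ with $w\equiv d\bmod2$,
$$
\big(c_3(d)+o(1)\big)\frac{(w/2)^{d-1}}{(d-1)!}\leq b^{odd}(w,d)\leq b(w,d)\leq\big(c_5(d)+o(1)\big)\frac{(w/2)^{d-1}}{(d-1)!},
$$
where the constants are given by (\ref{eq:c}).
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:open}
Conjectures (\ref{eq:BK}) and (\ref{eq:odd}) predict that the true constant in (c) is the coefficient of $t^d$ in $(1-t+t^2/6)^{-1}$. This coefficient has order $((3+\sqrt3)/6)^d\approx0.789^d$, whereas $c_3(d)$ and $c_5(d)$ have order $(2/3)^d$ and $(4/5)^d$.

The lower bound falls short because there are more period polynomials over $\F_3$ than over $\Q$. The first extra one is $\rho_{(2,10)}$, in weight $14$. By Theorem \ref{thm:rank}, reducing $C_{w,d}$ modulo $2$ or $3$ cannot give more than $N_3(w,d)$. For the same reason, part (a) implies neither the presentation of $\dg^{odd}$ over $\Q$ nor the koszulity of $U(\MM_0)$.
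\end{remark}

\end{document}
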